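\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem*{cnjctr}{Conjecture}
\newtheorem{hypthss}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\J}{\mathcal{J}}

\begin{document}
\title[3-tuples with exactly $r$ prime factors]{3-tuples have exactly $r$ prime factors infinitely often, for every large $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\{h_1,h_2,h_3\}$ be admissible. We show that, for every sufficiently large $r$, the product $(n+h_1)(n+h_2)(n+h_3)$ is a product of exactly $r$ distinct primes for infinitely many $n$. We prove the same for every admissible $k$-tuple of linear functions when $k$ is a sufficiently large prime. For all odd $k$ we show that values of $r$ of both parities occur. The parity obstruction is avoided by sieving many overlapping dilates of the tuple at the same time.
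\end{abstract}
\maketitle

\section{Introduction}
Let
\begin{equation}
L_i(n)=a_in+b_i,\qquad a_i>0,\qquad 1\le i\le k,
\end{equation}
be distinct linear functions with integer coefficients, and put $\Pi(n)=L_1(n)\cdots L_k(n)$. The tuple is \emph{admissible} if no prime divides $\Pi(n)$ for every $n$. We say that an integer $r$ is \emph{attained} if there are infinitely many $n\ge1$ for which $\Pi(n)$ is a product of exactly $r$ distinct primes. The following statement is expected, and the case $r=k$ is the prime $k$-tuples conjecture.

\begin{cnjctr}
For an admissible $k$-tuple, every $r\ge k$ is attained.
\end{cnjctr}

Weighted sieves show that $\Pi(n)$ has \emph{at most} $r_k$ prime factors infinitely often. One may take $r_2=3$ (Chen \cite{Chen}), $r_3=7$ (Maynard \cite{May3}), and $r_k=k\log k+O(k)$ in general; see \cite{Mayk,Lew} for small $k$. They do not identify any one value of $r$ which is attained. Because of the parity phenomenon, they cannot even rule out that all attained values have the same parity.

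For $k=2$ this difficulty has been overcome. Building on work of Heath-Brown \cite{HB84}, Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY} proved that $\Omega(n)=\Omega(n+1)=r$ infinitely often for each $r\ge4$. The recent dilation graph method \cite{OAI,LWW,Lic,Hug} gives much more, including primes $p$ for which $p+2$ has a specified number of prime factors (see Hughes \cite[Theorem 12]{Hug}). These arguments deal with two linear functions only.

For $k\ge3$, the Liouville function of $\Pi(n)$ is known to take both signs (see Tao and Ter\"av\"ainen \cite{TTodd} and Ter\"av\"ainen \cite{Ter}), but these results concern typical $n$, for which the number of prime factors is unbounded. The Maynard--Tao sieve \cite{MayGaps} shows that $r=k$ is attained for many tuples, without saying for which. We know of no earlier result showing that a given $r$ is attained for a given tuple with $k\ge3$.

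\section{Main Results}
\begin{thrm}\label{thrm:Three}
Let $\{n+h_1,n+h_2,n+h_3\}$ be admissible. There is an $r_0$ such that, for every $r\ge r_0$, there are infinitely many $n$ for which $(n+h_1)(n+h_2)(n+h_3)$ is a product of exactly $r$ distinct primes.
\end{thrm}

Thus the conjecture above holds for $n(n+2)(n+6)$ with at most finitely many exceptions $r$. We obtain the same conclusion for arbitrarily long tuples, and there the leading coefficients may be arbitrary.

\begin{thrm}\label{thrm:Large}
Let $k$ be a sufficiently large prime. There is an $r_0(k)$ such that, for every admissible $k$-tuple of linear functions, every $r\ge r_0(k)$ is attained.
\end{thrm}

\begin{thrm}\label{thrm:Odd}
Let $k\ge3$ be odd. There is an $R_0(k)$ such that, for every admissible $k$-tuple of linear functions and every integer $R\ge R_0(k)$, the interval $[kR,kR+2k)$ contains both an even and an odd attained value. In particular $\mu(\Pi(n))$ takes each of the values $\pm1$ infinitely often with $\Omega(\Pi(n))\ll_k1$.
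\end{thrm}

These results do not lower the bound $r_3=7$, and they do not prescribe the number of prime factors of the individual $L_i(n)$. The constant $r_0$ in Theorem \ref{thrm:Three} depends on the tuple, and our proof does not give a value for it.

The proofs use many copies of the tuple, each multiplied by its own integer $D$, arranged so that each integer involved belongs to many copies. Removing the factor $D$ lowers the number of prime factors of the product by exactly $k\Omega(D)$, and we are able to prescribe $\Omega(D)$ for each copy. This reduces the problem to one about $\Omega(\Pi(n))$ modulo $k$. For odd $k$ the new problem has no parity obstruction.

To state the reduction we need some notation. We shall sieve auxiliary functions, normalised as in Heath-Brown \cite{HB97}.

\begin{hypthss}\label{hyp}
The functions $\ell_v(x)=\alpha_vx+\beta_v$ are indexed by a set $V$ of size $K$. The $\alpha_v$ are positive and have the same prime factors, which include all primes up to $K$. None of these primes divides any $\beta_v$. For $v\ne v'$ the integer $\alpha_v\beta_{v'}-\alpha_{v'}\beta_v$ is non-zero and is composed of these primes.
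\end{hypthss}

Given such a family and a large $N$, we let $\x$ be chosen uniformly at random from the integers $x\in[N,2N)$ for which no $\ell_v(x)$ has a prime factor less than $N^{1/K^2}$. Probabilities and expectations refer to $\x$ unless we say otherwise. Limits as $N\to\infty$ are taken with everything else fixed.

Let $\J$ be a finite set of positive integers, let $J=\#\J$, and consider the grid $\{1,\dots,B\}^{\J}$. We take $V$ to be the set of its axis-parallel lines, so $K=JB^{J-1}$. The line through a point $\omega$ in direction $j$ is denoted by $v(\omega,j)$.

Put $A=a_1\cdots a_k$. A \emph{pattern in $\J$} is a pair $(p,t)$, with $p$ prime and $t\in\Z$, such that $\Pi(t)$ is square-free and the \emph{entries}
\begin{equation}
j_i=\frac{pA}{a_i}L_i(t),\qquad 1\le i\le k,
\end{equation}
all lie in $\J$. The entries are distinct, and the set of entries determines the pattern. The \emph{weight} of the pattern at $\omega$ is
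\begin{equation}\label{eq:Weight}
\Omega(\Pi(t))+\sum_{i=1}^k\Omega\bigl(\ell_{v(\omega,j_i)}(\x)\bigr).
\end{equation}
Let $P_N(\rho)$ be the probability, for uniformly random $\omega$, that some pattern in $\J$ has weight congruent to $\rho\pmod k$ at $\omega$.

\begin{prpstn}\label{prpstn:Main}
Consider an admissible $k$-tuple with $k\ge2$, and let $\beta>0$. Suppose that $\J$ contains a pattern, and that $\Omega(\Pi(t))\le E$ for all patterns in $\J$. Let $B$ be large in terms of $k,\beta,J,E$, and let $R\ge B^{J+1}$ be an integer.

Then there is a family $(\ell_v)_{v\in V}$ satisfying Hypothesis \ref{hyp} with the following property. If $0\le\rho<2k$ and $\limsup_{N\to\infty}P_N(\rho)\ge\beta$, then $kR+\rho$ is attained.
\end{prpstn}

The next two propositions show that all residue classes occur.

\begin{prpstn}\label{prpstn:Large}
Let $k$ be a sufficiently large prime, let $\J$ be the set of entries of a pattern, and let $B$ be large in terms of $k$. For any family satisfying Hypothesis \ref{hyp}, any $\rho$ and all large $N$, we have $P_N(\rho)\ge k^{-3k}$.
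\end{prpstn}

\begin{prpstn}\label{prpstn:Three}
Let $\{n+h_1,n+h_2,n+h_3\}$ be admissible. There is an $H$ such that the following holds with $\J=\{1,\dots,H\}$ and $B$ large. For any family satisfying Hypothesis \ref{hyp}, any $\rho$ and all large $N$, we have $P_N(\rho)\ge1/H$.
\end{prpstn}

Theorem \ref{thrm:Three} follows at once from Propositions \ref{prpstn:Main} and \ref{prpstn:Three}.

For the other two theorems, the fundamental lemma of the sieve gives a large $t$ with $\Pi(t)$ square-free and $\Omega(\Pi(t))\ll_k1$. Let $\J$ be the set of entries of $(2,t)$. Propositions \ref{prpstn:Main} and \ref{prpstn:Large} then give Theorem \ref{thrm:Large}. For any $k$ we have $\sum_{0\le\rho<k}P_N(\rho)\ge1$, so $\limsup P_N(\rho)\ge1/k$ for some $\rho<k$. By Proposition \ref{prpstn:Main} both $kR+\rho$ and $kR+\rho+k$ are attained, which gives Theorem \ref{thrm:Odd}.

Several ingredients come from earlier work. The observation that dilation changes the parity when $k$ is odd underlies \cite{TTodd}. The grid is the usual hypergraph encoding of an arithmetic progression, as in Frankl and R\"odl \cite{FR}. The proof of Proposition \ref{prpstn:Three} uses Chen's weights \cite{Chen} and Tao's entropy decrement argument \cite{Tao}. It also follows Tao and Ter\"av\"ainen \cite{TTval}, who used Kneser's theorems to study $\Omega$ modulo $3$ at three consecutive integers with no almost-prime restriction.

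\section{Proof of Proposition \ref{prpstn:Main}}
We first record what the sieve tells us about $\x$. Put $\eta=K^{-2}$. Given $\epsilon>\eta$, we write $\ell_v(\x)=\s_v\m_v$, where $\s_v$ is composed of the primes below $N^\epsilon$ and $\m_v$ of the remaining primes. Given $\delta>0$, we let $\mathcal S$ be the set of square-free $s\le N^\delta$ composed of primes in $[N^\eta,N^\epsilon)$.

\begin{prpstn}\label{prpstn:Sieve}
Let $(\ell_v)$ satisfy Hypothesis \ref{hyp}, with $K$ large, and let $N\to\infty$.

\textup{(i)} The variable $\x$ ranges over $\gg N/(\log N)^K$ integers, and each $\ell_v(\x)$ is square-free with probability $1-o(1)$. If $d\le N^{1/2}$ has no prime factor below $N^\eta$, then
\[\PP(d\mid\ell_v(\x))=(1+O(e^{-K}))/d.\]

\textup{(ii)} Let $m\ge1$, $0<\delta\le1/10$ and $0<\epsilon\le\delta/(10m)$, and let $K$ be large in terms of these. Let $v_1,\dots,v_m$ be distinct, let $s_i\in\mathcal S$, and let $d_i$ have no prime factor below $N^\epsilon$, with $\prod s_id_i\le N^{1-4\delta}$. If the $s_id_i$ are pairwise coprime, then
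\[\PP(\s_{v_i}=s_i\text{ and }d_i\mid\m_{v_i}\text{ for all }i)=\bigl(1+O(e^{9m-\delta/\epsilon})\bigr)\prod_{i=1}^m\frac{\eta}{\epsilon s_id_i}.\]
Otherwise the probability is zero.

\textup{(iii)} If $K$ is also large in terms of $k$, then for every $a$
\[\frac{\eta}{\epsilon}\sum_{\substack{s\in\mathcal S\\ \Omega(s)\equiv a\ (\mathrm{mod}\ k)}}\frac1s=\frac1k+O(e^{-\delta/\epsilon}).\]
The constants in the $O$-terms are absolute.
\end{prpstn}

When we sum the main term in (ii) with bounded coefficients we may ignore the coprimality condition. Tuples with a common prime factor contribute $o(1)$, since $\sum_{p\ge N^\eta}p^{-2}=o(1)$.

We now deduce Proposition \ref{prpstn:Main}, in four steps.

\emph{Step 1: labelling the grid.} Put $C=\lfloor B^{1/3}\rfloor$. Given a function $c:V\to\{1,\dots,C,\infty\}$ and $0\le\rho<2k$, we call a point $\omega$ \emph{useful} if for some pattern we have
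\begin{equation}\label{eq:Useful}
\Omega(\Pi(t))+\sum_{i=1}^kc(v(\omega,j_i))=\rho+k(w-2)
\end{equation}
with $w$ an integer. Necessarily $1\le w\le2C$.

Choose labels $w(\omega)\in\{1,\dots,2C\}$ independently and uniformly. Suppose that $(c,\rho)$ has at least $\beta B^J/2$ useful points. The probability that \eqref{eq:Useful} never holds with $w=w(\omega)$ is then at most $\exp(-\beta B^J/4C)$. For large $B$ we have
\[2k(C+1)^{JB^{J-1}}\exp(-\beta B^J/4C)<1.\]
We may therefore fix the labels so that, for every $(c,\rho)$ with at least $\beta B^J/2$ useful points, some point and pattern satisfy \eqref{eq:Useful} with $w=w(\omega)$.

\emph{Step 2: choosing the dilations.} Let $Z$ be an integer exceeding $K$, $A$, $\max\J$ and all the numbers $|a_ib_j-a_jb_i|$, and put $Q=(Z!)^2$. For integers $u_0$ and $u_l$ ($l\in\J$) we define
\[D_\omega=1+Q\Bigl(u_0+\sum_{l\in\J}\omega_lu_l\Bigr),\qquad y_\omega=-Q\sum_{l\in\J}l\,\omega_lu_l.\]
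Then
\begin{equation}
y_\omega+jD_\omega=j+Q\Bigl(ju_0+\sum_{l\in\J}(j-l)\omega_lu_l\Bigr)
\end{equation}
does not involve $\omega_j$. It thus depends only on the line $v=v(\omega,j)$, and we call it $z_v$. Different lines give different affine functions of $\mathbf u$.

We claim that $\mathbf u$ can be chosen so that the $z_v$ are distinct, and the $D_\omega$ are positive, square-free and pairwise coprime with
\begin{equation}\label{eq:Labels}
\Omega(D_\omega)=w(\omega).
\end{equation}
Let $U_\omega$ be pairwise coprime products of $w(\omega)-1$ distinct primes, all larger than $\max(Z,B^J)$, and let $U=\prod U_\omega$. For each prime $q\mid U_\omega$, take the $u_l$ ($l\in\J$) congruent to $1,B,\dots,B^{J-1}$ modulo $q^2$, and then take $u_0$ so that $D_\omega\equiv q\pmod{q^2}$. By the uniqueness of base $B$ expansions, $q\nmid D_{\omega'}$ for $\omega'\ne\omega$. This defines a residue class $\mathbf u^*\pmod{U^2}$.

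The affine forms $D_\omega(\mathbf u^*+U^2\mathbf t)/U_\omega$ have integer coefficients. Their linear parts have positive coefficients and are pairwise non-proportional. Their product has no fixed prime divisor $q$: for $q\mid U$ this holds by construction, and for $q\nmid U$ we may take $\mathbf u\equiv0\pmod q$. By the theorem of Green, Tao and Ziegler \cite{GT,GTm,GTZ}, forms with these properties are simultaneously prime at $\gg T^{J+1}/(\log T)^{B^J}$ points $\mathbf t\in[T,2T]^{J+1}$. Only $O(T^J)$ points make two of these primes equal, or two of the $z_v$ equal. Taking $T$ large proves the claim.

\emph{Step 3: choosing a progression.} We impose congruences on an integer $X$. First we require $Q\mid X$.

Next let $q>Z$ be a prime dividing some $D_\omega$ or some difference $z_v-z_{v'}$. If $q\mid D_\omega$ we require $q\mid X+y_\omega$; there is only one such $\omega$. Otherwise we require $q\nmid X+z_v$ for all $v$. Since $q>K$, in either case we can fix $X\pmod{q^2}$ so that no $X+z_v$ is divisible by $q^2$.

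Each $X+z_v$ is divisible by at most $2CB^J\le R$ of these primes. We bring this number up to exactly $R+2$ by imposing conditions $X+z_v\equiv q\pmod{q^2}$, each with a new prime $q>Z$. Such a prime divides no other $X+z_{v'}$.

The conditions define a progression $X=Wx+X_0$, where $W$ is $Q$ times the product of all the $q^2$. If $v$ has direction $j$, then $X+z_v\equiv j\pmod Q$, and so
\begin{equation}\label{eq:Factor}
X+z_v=j\,F_v\,\ell_v(x).
\end{equation}
Here $F_v$ is a product of $R+2$ distinct primes larger than $Z$, and $\ell_v$ is an integer linear function whose values are coprime to $W$. Its leading coefficient $W/(jF_v)$ has the same prime factors as $W$. Every prime factor of $z_v-z_{v'}$ divides $W$, so Hypothesis \ref{hyp} holds. Also $D_\omega\mid F_v$ whenever $\omega$ lies on $v$.

\emph{Step 4: conclusion.} Let $c(v)=\Omega(\ell_v(\x))$ if $\ell_v(\x)$ is square-free with at most $C$ prime factors, and let $c(v)=\infty$ otherwise. For large $N$, at most four prime factors of $\ell_v(\x)$ exceed $N^{1/4}$. By Proposition \ref{prpstn:Sieve}(i), the expected number of the others is $O(\log K)$. Hence
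\[\PP(c(v)=\infty)\ll(\log K)/C+o(1),\]
and for large $B$ this probability is at most $\beta/4J$.

Suppose that $N$ is large and $P_N(\rho)\ge3\beta/4$. Then the expected number of useful points is at least $\beta B^J/2$, so some value $x$ of $\x$ has this many. Step 1 provides a point $\omega$ and a pattern $(p,t)$ satisfying \eqref{eq:Useful} with $w=w(\omega)$. Both $Q$ and $D_\omega$ divide $X+y_\omega$, they are coprime, and $pA\mid Q$. Thus
\[n=t+\frac{X+y_\omega}{pAD_\omega}\]
is an integer. Writing $v_i=v(\omega,j_i)$, we find from \eqref{eq:Factor} that
\[L_i(n)=\frac{a_i}{pAD_\omega}\bigl(X+y_\omega+j_iD_\omega\bigr)=L_i(t)\cdot\frac{F_{v_i}}{D_\omega}\cdot\ell_{v_i}(x).\]
The three factors on the right are square-free and pairwise coprime. A prime dividing two of the $L_i(n)$ is less than $Z$, so it would divide two of the $L_i(t)$, which is impossible. Therefore $\Pi(n)$ is square-free. By \eqref{eq:Useful} and \eqref{eq:Labels},
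\[\Omega(\Pi(n))=\rho+k(w(\omega)-2)+k(R+2-w(\omega))=kR+\rho.\]
Since $n\gg N$ and $N$ can be arbitrarily large, Proposition \ref{prpstn:Main} follows.

\section{Proof of Proposition \ref{prpstn:Sieve}}
We use the fundamental lemma in the following form \cite[Lemma 6.8]{FI}. Suppose that $g$ is multiplicative, $0\le g(p)<1$, and
\[\prod_{w\le p<z}(1-g(p))^{-1}\le L\Bigl(\frac{\log z}{\log w}\Bigr)^\kappa\qquad(2\le w<z).\]
If $u\ge9\kappa+1$, there are upper and lower sieve weights of level $z^u$, bounded by $1$, with
\[\sum_d\lambda_d^\pm g(d)=\bigl(1+O(L^{10}e^{9\kappa-u})\bigr)\prod_{p<z}(1-g(p)).\]

To sift $\prod\ell_v(x)$ by the primes below $N^\eta$ we take $g(p)=K/p$ for $p\nmid\alpha_v$, and $g(p)=0$ otherwise. We may take $\kappa=K$ and $L=e^{O(K)}$, because the primes in $(K,2K]$ contribute at most $\prod_{p\le2K}p$ to the product. With level $N^\delta$ the relative error is $e^{O(K)-\delta K^2}\le e^{-K}$.

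Let $q\le N^{1-4\delta}$ have no prime factor below $N^\eta$. It follows that any residue class modulo $q$ contains
\begin{equation}\label{eq:Fund}
(1+O(e^{-K}))\frac{NV_0}{q},\qquad V_0=\prod_{p<N^\eta}(1-g(p))\gg(\log N)^{-K},
\end{equation}
possible values of $\x$, the remainder terms being $O(N^{\delta+o(1)})$. The number of $x\in[N,2N)$ with $p^2\mid\ell_v(x)$ for some $p\ge N^\eta$ is $O(N^{1-\eta})$. Taking $\delta=1/10$ gives (i).

For (ii), no prime divides two of the $\ell_v(x)$, so we may assume coprimality. Then $s_id_i\mid\ell_{v_i}(x)$ for all $i$ precisely when $x=x_0+qx'$, where $q=\prod s_id_i$. In this progression we must also sift $\prod_i\ell_{v_i}(x)/s_i$ by the primes $p\in[N^\eta,N^\epsilon)$. Such a prime excludes $m$ classes of $x'$ if $p\nmid q$, and one class if $p\mid q$. At most $1/\eta$ primes divide $q$. So this second sieve has $\kappa=m$, $L=1+o(1)$ and density $(1+o(1))(\eta/\epsilon)^m$. With level $N^\delta$ its relative error is $O(e^{9m-\delta/\epsilon})$.

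If $\Lambda_1^\pm$ and $\Lambda_2^\pm$ are the majorants and minorants given by the two sieves, the indicator function of the doubly sifted set lies between
\[\Lambda_1^-\Lambda_2^++\Lambda_1^+\Lambda_2^--\Lambda_1^+\Lambda_2^+\qquad\text{and}\qquad\Lambda_1^+\Lambda_2^+.\]
The main terms factor, and the remainders total $O(N^{2\delta+o(1)})$, while $N/q\ge N^{4\delta}$. Dividing by \eqref{eq:Fund} with $q=1$ gives (ii).

For (iii), we first drop the condition $s\le N^\delta$. For a $k$th root of unity $\xi$, Mertens' theorem gives
\[\frac\eta\epsilon\sum_s\frac{\xi^{\Omega(s)}}{s}=\Bigl(\frac\epsilon\eta\Bigr)^{\xi-1}+o(1).\]
When $\xi\ne1$ this is as small as we please for large $K$. By Rankin's trick with exponent $1/(\epsilon\log N)$, the terms with $s>N^\delta$ contribute $O(e^{-\delta/\epsilon})$. This proves (iii).

\section{Proof of Proposition \ref{prpstn:Large}}
The idea is that $\Omega(\s_v)$ is quasirandom modulo $k$, while $\Omega(\m_v)$ varies too little to cancel it.

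Here the grid has $k$ directions, which we label $1,\dots,k$. We take
\[m=2^{k-1},\qquad\delta=\frac1{10m},\qquad\epsilon=k^{-10k},\qquad\zeta=k^{-4k}.\]
Let $V_i$ be the set of lines in direction $i$, which is a grid of dimension $k-1$. A \emph{cylinder} in $V_i$ is a set whose indicator function is independent of one of the $k-1$ coordinates, and a \emph{cell} is an intersection of cylinders. For real $f$ on $V_i$, let $\|f\|_\square^m$ be the average, over all axis-parallel boxes, of the product of $f$ over the $m$ corners. By $k-1$ applications of the Cauchy--Schwarz inequality, $|\E_{v\in V_i}f(v)1_Y(v)|\le\|f\|_\square$ for every cell $Y$.

By Proposition \ref{prpstn:Sieve}(ii) and (iii), for $m$ distinct lines each vector of residues $(\Omega(\s_v)\bmod k)$ has probability at least $k^{-m}(1-O(e^{9m-\delta/\epsilon}))$. This vector is therefore within $O(e^{9m-\delta/\epsilon})$ of uniform in total variation. Put $f_a(v)=1_{\Omega(\s_v)\equiv a}-1/k$. At most a proportion $k/B$ of boxes are degenerate, so for large $k$ and $B$
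\begin{equation}\label{eq:Box}
\E\|f_a\|_\square\le\bigl(O(e^{9m-\delta/\epsilon})+k/B\bigr)^{1/m}\le\exp(-k^{9k}).
\end{equation}

By Proposition \ref{prpstn:Sieve}(i), the number of primes in $[N^\epsilon,N^{1/4}]$ dividing $\ell_v(\x)$ has mean $\log(1/\epsilon)+O(1)$ and variance $O(k\log k)$. With probability $1-o(1)$ it differs from $\Omega(\m_v)$ by at most $4$. By Chebyshev's inequality and the pigeonhole principle there is an integer $t_i$ such that, for random $v\in V_i$, the probability that $\Omega(\m_v)=t_i$ is $\gg(k\log k)^{-1/2}$. Since $k$ is large,
\begin{equation}\label{eq:Atom}
\PP(\Omega(\m_v)=t_i)\ge5/k.
\end{equation}

Let $c(v)=\Omega(\ell_v(\x))\bmod k$. For each value of $\x$ we apply weak regularity \cite{FK}. There is a partition of $V_i$ into at most $2^{k\zeta^{-2}}$ cells such that, if $\phi_a(v)$ is the proportion of the part containing $v$ on which $c=a$, then
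\begin{equation}\label{eq:Regular}
\bigl|\E_{v\in V_i}(1_{c(v)=a}-\phi_a(v))1_Y(v)\bigr|\le\zeta
\end{equation}
for every $a$ and every cell $Y$. Indeed, if \eqref{eq:Regular} fails we refine the partition by the $k-1$ cylinders defining $Y$. This increases $\sum_a\E_v\phi_a(v)^2\le1$ by at least $\zeta^2$, so it happens at most $\zeta^{-2}$ times.

Let $S(v)=\{a:\phi_a(v)\ge k^{-2}\}$, a non-empty set which is constant on each part. For random $v\in V_i$ we have $\PP(c(v)\notin S(v))\le1/k$. Summing over parts and using \eqref{eq:Box},
\[\PP\bigl(\Omega(\s_v)+t_i\in S(v)\bigr)\le\frac{\E\#S(v)}k+2^{k\zeta^{-2}}\sum_a\E\|f_a\|_\square\le\frac{\E\#S(v)+1}{k}.\]
If $\Omega(\m_v)=t_i$ then one of these two events occurs. Hence \eqref{eq:Atom} gives $\E\#S(v)\ge3$.

Now let $\omega$ be random, and let $v_i=v(\omega,i)$. The sum $\sum_i\#S(v_i)$ is at most $k^2$ and has mean at least $3k$, so it is at least $2k$ with probability at least $1/k$. In that case $S(v_1)+\dots+S(v_k)=\Z/k\Z$ by the Cauchy--Davenport theorem, since $k$ is prime. Thus for any residue $\rho'$
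\[\sum_{e_1+\dots+e_k\equiv\rho'}\E\prod_{i=1}^k\phi_{e_i}(v_i)\ge k^{-2k-1}.\]

We replace the factors $\phi_{e_i}(v_i)$ by $1_{c(v_i)=e_i}$, one at a time. When $\x$ and $\omega_i$ are fixed, each of the other factors is a $[0,1]$-valued function on $V_i$ which is independent of one coordinate. Their product is a convex combination of indicator functions of cells, so by \eqref{eq:Regular} each replacement changes a term by at most $\zeta$. Taking $\rho'=\rho-\Omega(\Pi(t))$, we obtain
\[P_N(\rho)\ge k^{-2k-1}-k^k\zeta\ge k^{-3k}.\]

\section{Proof of Proposition \ref{prpstn:Three}}
When $k=3$ the large prime factors vary too much for the last argument to apply. We replace it by one sieve estimate and one combinatorial statement.

We call a random colouring with values in $\Z/3\Z$ \emph{$M$-spread} if any $M$ distinct points receive the same colour with probability at most $0.65$. What matters is that $0.65<2/3$.

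\begin{prpstn}\label{prpstn:Chen}
There are absolute constants $M$ and $K_0$ such that the following holds. Let $(\ell_v)$ satisfy Hypothesis \ref{hyp} with $K\ge K_0$, and let $N$ be large. Then for any integers $e_v$ the colouring $v\mapsto\Omega(\ell_v(\x))+e_v\bmod3$ is $M$-spread.
\end{prpstn}

\begin{prpstn}\label{prpstn:Colour}
Let $\{n+h_1,n+h_2,n+h_3\}$ be admissible and let $M\ge2$. There is an $H$ such that, for every $M$-spread random colouring of $\{1,\dots,H\}$ and every $\rho\in\Z/3\Z$, with probability at least $1/H$ there is a pattern in $\{1,\dots,H\}$ whose entries have colours summing to $\rho$.
\end{prpstn}

For each $\omega$, colour $j$ by $\Omega(j)+\Omega(\ell_{v(\omega,j)}(\x))$. This is $M$-spread by Proposition \ref{prpstn:Chen}. The entries of a pattern are $j_i=p(t+h_i)$, so the sum of their colours is congruent modulo $3$ to the weight \eqref{eq:Weight}. Proposition \ref{prpstn:Colour} now gives Proposition \ref{prpstn:Three}.

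\section{Proof of Proposition \ref{prpstn:Chen}}
We choose absolute constants in the following order: $\delta$ small, then $\epsilon$ small, then $M$ and $K_0$ large. Let $C_0$ be a constant with $\ell_v(x)<C_0N$ for all $v$ and all $x<2N$. Put $z=N^{1/10}$ and $y=(C_0N)^{1/3}$.

We use Chen's weight
\[\mathcal W(m)=1_{p\mid m\Rightarrow p\ge z}\Bigl(1-\frac12\#\{p\mid m:z\le p<y\}\Bigr)\]
and the set $\mathcal B=\{p_1p_2p_3:z\le p_1<y\le p_2<p_3\}$. If $m<C_0N$ is square-free with $\Omega(m)\ge3$, then $\mathcal W(m)>0$ only when $m\in\mathcal B$. Thus
\begin{equation}\label{eq:ChenIneq}
\mathcal W(m)\le\tfrac12 1_{\mathcal B}(m).
\end{equation}

We first minorise $\mathcal W$ by a divisor sum. Put $D=N^{1/2-3\delta}$. Let $\lambda^-_d$ and $\lambda^+_{d,p}$ be the linear sieve weights \cite[Chapters 11, 12]{FI} for the primes in $[N^\epsilon,z)$, of levels $D$ and $D/p$ respectively. Define
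\[\theta(m)=\sum_{d\mid m}\theta_d=\sum_{d\mid m}\lambda_d^--\frac12\sum_{\substack{p\mid m\\z\le p<y}}\sum_{d\mid m}\lambda^+_{d,p}.\]
Then $|\theta_d|\le1$, the support of $\theta_d$ lies in $d\le D$, and $\sum|\theta_d|/d\ll1/\epsilon$. If $m<C_0N$ has no prime factor below $N^\epsilon$, then $\theta(m)\le\mathcal W(m)$ and $\theta(m)\ll2^{1/\epsilon}$. With $F$ and $f$ the linear sieve functions, we have
\[\sigma:=\sum_d\frac{\theta_d}d\ge10\epsilon\Bigl(f(5)-\frac12\int_{1/10}^{1/3}F(5-10\alpha)\frac{d\alpha}\alpha-O(\delta)\Bigr).\]

Now $10e^{-\gamma}f(5)\ge10e^{-\gamma}f(4)=5\log3>5.493$. We have $sF(s)=2e^\gamma$ for $1\le s\le3$, and
\[sF(s)=2e^\gamma\Bigl(1+\int_2^{s-1}\frac{\log(t-1)}t\,dt\Bigr)\le2e^\gamma\bigl(1+0.15(s-3)\bigr)\qquad(3\le s\le4),\]
since the integral is convex in $s$ and equals $0.147\dots$ at $s=4$. Hence
\begin{align*}
10e^{-\gamma}\int_{1/10}^{1/3}F(5-10\alpha)\frac{d\alpha}\alpha&\le\int_{1/10}^{1/3}\frac{4\,d\alpha}{\alpha(1-2\alpha)}+0.6\int_{1/10}^{1/5}\frac{2-10\alpha}{\alpha(1-2\alpha)}\,d\alpha\\
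&=4\log8+0.6\log\frac{27}{16}<8.632.
\end{align*}
Since $5.493-8.632/2=1.177$, for small $\delta$ we obtain
\begin{equation}\label{eq:Sigma}
\sigma\ge1.17e^\gamma\epsilon.
\end{equation}

Next we bound the probability that $\m_v\in\mathcal B$, by switching. Fix $s\in\mathcal S$. If $\ell_v(\x)=sm$, then $m$ lies in an interval of length $\alpha_vN/s$ at that order of magnitude, and in a reduced class modulo $\alpha_v$. It also avoids $K-1$ reduced classes modulo each $p<N^\eta$ with $p\nmid\alpha_v$. By the prime number theorem the interval contains $(c+O(\delta))\alpha_vN/(s\log N)$ elements of $\mathcal B$, where, as in \cite{Chen},
\[c=\int_{1/10}^{1/3}\frac{\log(2-3\alpha)}{\alpha(1-\alpha)}\,d\alpha<0.493.\]

We apply the fundamental lemma with level $N^\delta$. The remainders are negligible, because $\mathcal B$ satisfies the Bombieri--Vinogradov theorem \cite{Mot}. By Mertens' theorem,
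\[\frac{\alpha_v}{\varphi(\alpha_v)}\prod_{\substack{p<N^\eta\\p\nmid\alpha_v}}\Bigl(1-\frac{K-1}{p-1}\Bigr)=V_0\prod_{p<N^\eta}\Bigl(1-\frac1p\Bigr)^{-1}=(1+o(1))V_0e^\gamma\eta\log N.\]
Dividing by \eqref{eq:Fund} with $q=1$, we get $\PP(\s_v=s,\ \m_v\in\mathcal B)\le(c+O(\delta))e^\gamma\eta/s$. Since $\sum_{s\in\mathcal S}1/s\le(1+o(1))\epsilon/\eta$, it follows that
\begin{equation}\label{eq:Switch}
\PP(\s_v\in\mathcal S,\ \m_v\in\mathcal B)\le\tfrac12e^\gamma\epsilon.
\end{equation}

For $a\in\Z/3\Z$ put
\[\Theta_{v,a}=1_{\s_v\in\mathcal S}\,1_{\Omega(\s_v)+e_v\equiv a}\,\theta(\m_v).\]
Since $(N^\delta D)^2=N^{1-4\delta}$, Proposition \ref{prpstn:Sieve}(ii) and (iii) give, for $v\ne v'$,
\[\E\Theta_{v,a}=\frac\sigma3+O(\epsilon^{-1}e^{-\delta/\epsilon}),\qquad\E\Theta_{v,a}\Theta_{v',a}=\frac{\sigma^2}9+O(\epsilon^{-2}e^{-\delta/\epsilon}).\]
Fix $M$ distinct indices $v$, and let $Y_a$ be the average of $\Theta_{v,a}$ over them. Then
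\begin{equation}\label{eq:Variance}
\E(Y_a-\sigma/3)^2\ll\epsilon^{-2}e^{-\delta/\epsilon}+4^{1/\epsilon}/M\ll\epsilon^4.
\end{equation}

Let $E_a$ be the event that all $M$ indices have colour $a$. On $E_a$, if $\Theta_{v,a}\ne0$ then $\m_v>1$ and $3\mid\Omega(\m_v)$. So \eqref{eq:ChenIneq} applies to $\m_v$, except on the event, of probability $o(1)$, that it is not square-free. The $E_a$ are disjoint, so \eqref{eq:Variance} and \eqref{eq:Switch} give
\[\frac\sigma3\sum_a\PP(E_a)-O(\epsilon^2)\le\sum_a\E(1_{E_a}Y_a)\le\frac14e^\gamma\epsilon+o(1).\]
By \eqref{eq:Sigma}, $\sum_a\PP(E_a)\le0.25/0.39+O(\epsilon)\le0.65$, as required.

\section{Proof of Proposition \ref{prpstn:Colour}}
After a translation we may assume that $1\le h_1<h_2<h_3$. Put $\Delta=\prod_{i<j}(h_j-h_i)$. Let $(\gamma_1,\gamma_2,\gamma_3)$ be a primitive integer vector proportional to $(h_3-h_2,h_1-h_3,h_2-h_1)$, and note that $|\gamma_2|>|\gamma_1|$.

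We use two theorems of Kneser \cite{Kne}. Let $B_1,B_2$ be sets of positive measure in a connected compact abelian group with Haar probability measure $\lambda$. Then the inner measure of $B_1+B_2$ is at least $\min(1,\lambda(B_1)+\lambda(B_2))$. If it equals $\lambda(B_1)+\lambda(B_2)<1$, then up to null sets $B_1$ and $B_2$ are preimages of arcs under one non-trivial character. We write characters additively.

\begin{lmm}\label{lmm:Kneser}
Let $A_1,A_2,A_3$ have positive measure in a connected compact metrisable abelian group, and suppose that
\begin{equation}\label{eq:Vanish}
\iint\prod_{i=1}^31_{A_i}(x+h_id)\,d\lambda(x)\,d\lambda(d)=0.
\end{equation}
Then $\sum\lambda(A_i)\le1$. If equality holds, there is a character $\chi\ne0$ such that, for $i=1,2$, the set $A_i$ is up to a null set the preimage of an arc under $\gamma_i\chi$.
\end{lmm}

\begin{proof}
Multiplication by $\gamma_i$ is surjective and preserves $\lambda$. Let $g_i(z)$ be the mean of $1_{A_i}$ over $\{x:\gamma_ix=z\}$, and let $B_i=\{g_i>0\}$. Then $A_i\subseteq\gamma_i^{-1}B_i$ up to a null set, so $\lambda(A_i)\le\lambda(B_i)$.

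The dual group is torsion-free, so the solutions of $\sum\chi_i=\sum h_i\chi_i=0$ are $\chi_i=\gamma_i\chi$. The left side of \eqref{eq:Vanish} is therefore
\[\sum_\chi\prod_i\widehat{1_{A_i}}(\gamma_i\chi)=(g_1*g_2*g_3)(0).\]
Hence $U=\{1_{B_1}*1_{B_2}>0\}$ meets $-B_3$ in a null set, and $\lambda(U)\le1-\lambda(B_3)$.

Along a suitable shrinking sequence of symmetric neighbourhoods of $0$, almost every point of $B_1$ and of $B_2$ is a point of density one. The sum of two such points lies in $U$. Both assertions follow on applying Kneser's theorems to the sets of density points.
\end{proof}

Suppose that Proposition \ref{prpstn:Colour} fails for every $H$. Taking a weak limit along a subsequence, we obtain a residue $\rho$ and an $M$-spread random colouring $\mathbf c$ of the positive integers in which almost surely no pattern has colour sum $\rho$. We derive a contradiction in four steps.

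\emph{Step 1: a measure-preserving system.} Let $\mathcal X=\Zh\times(\Z/3\Z)^{\Z}$, where $\Zh$ is the ring of profinite integers. Let $T$ add $1$ to the first component and shift the second. Write $\pi(x)$ for the first component of $x$, and $c(x)$ for the colour at $0$.

Extend $\mathbf c$ to $\Z$ arbitrarily. Let $\nu$ be a weak limit, as $Y\to\infty$, of the laws of $(\mathbf y,\mathbf c(\mathbf y+\cdot))$, with $\mathbf y$ uniform in $\{1,\dots,Y\}$ and independent of $\mathbf c$. Then $\nu$ is $T$-invariant and $\pi$ is Haar distributed.

For $q\ge1$ let $\mathcal M_q$ be the event that $c(x)=c(T^qx)=\dots=c(T^{(M-1)q}x)$. Since $\mathbf c$ is $M$-spread,
\begin{equation}\label{eq:Spread}
\int_{\mathcal M_q}\kappa(\pi(x))\,d\nu\le0.65\int_{\Zh}\kappa
\end{equation}
when $\kappa$ is the indicator function of a residue class. By approximation this holds for every integrable $\kappa\ge0$.

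Call $y\in\Zh$ \emph{good} if it is divisible by no square of a prime and by no prime factor of $\Delta$. Let $\Phi_d(x)$ be the indicator function of the event that all three $\pi(x)+h_id$ are good and $\sum_ic(T^{h_id}x)=\rho$.

If $y$ is a positive multiple of a prime $p$ and the $y+h_ip$ are good, then they are the entries of the pattern $(p,y/p)$. Testing goodness only at primes up to $w\ge\Delta$ gives a continuous majorant of $\Phi_p$, and affects a set of integers of upper density $O(1/w)$. Letting $w\to\infty$, we deduce that
\begin{equation}\label{eq:Avoid}
\Phi_p(x)=0\qquad\text{for almost all $x$ with $p\mid\pi(x)$.}
\end{equation}

\emph{Step 2: removing the divisibility condition.} We claim that
\begin{equation}\label{eq:Entropy}
\sum_p\frac1p\int\Phi_p\,d\nu<\infty.
\end{equation}
Let $\mathcal P_i$ be the set of primes in $(2^i,2^{i+1}]$, and put $N_i=2^{i+1}(1+h_3)$. Let $\mathbf Y_i=(\pi(x)\bmod p)_{p\in\mathcal P_i}$. Let $\mathbf Z_i$ record, for $1\le j\le N_i$, the colour $c(T^jx)$ and whether $\pi(x)+j$ is good. With $\HH$ denoting Shannon entropy, put
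\[e_i=\HH(\mathbf Z_i\mid\mathbf Y_1,\dots,\mathbf Y_{i-1})/N_i\in[0,\log6].\]

The variable $\mathbf Z_{i+1}$ consists of $\mathbf Z_i$ and a shift of $\mathbf Z_i$, and $T$ preserves the partition defined by each $\mathbf Y_l$. Hence $N_ie_{i+1}\le\HH(\mathbf Z_i\mid\mathbf Y_1,\dots,\mathbf Y_i)$. The $\mathbf Y_l$ are independent, so the symmetry of conditional mutual information gives
\[N_i(e_i-e_{i+1})\ge\HH(\mathbf Y_i)-\HH(\mathbf Y_i\mid\mathbf Z_i).\]

For $p\in\mathcal P_i$, the set of $1\le j\le p$ with $\Phi_p(T^jx)=1$ is determined by $\mathbf Z_i$. Let its size be $p\phi_p$. By \eqref{eq:Avoid}, $-\pi(x)\bmod p$ almost surely avoids this set. Thus
\[\HH(\mathbf Y_i)-\HH(\mathbf Y_i\mid\mathbf Z_i)\ge-\sum_{p\in\mathcal P_i}\int\log(1-\phi_p)\,d\nu\ge\sum_{p\in\mathcal P_i}\int\Phi_p\,d\nu.\]
Dividing by $N_i$ and summing over $i$ proves \eqref{eq:Entropy}.

\emph{Step 3: the Kronecker factor.} Almost every ergodic component $\nu'$ of $\nu$ satisfies \eqref{eq:Entropy}, and has $\pi$ Haar distributed. Fix such a component. Its Kronecker factor is a rotation by some $\alpha$ on a compact metrisable abelian group $G$.

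The map $\pi$ factors through $G$, and after a translation we may regard it as a homomorphism $G\to\Zh$ with $\pi(\alpha)=1$. Its dual identifies the characters of $\Zh$ with all the eigenvalues that are roots of unity. The kernel $G_0$ therefore has torsion-free dual, and is connected.

For bounded $f_i$, with conditional expectations $\tilde f_i$ on $G$, we have
\begin{equation}\label{eq:Limit}
\lim_{P\to\infty}\E_{p\le P}\int\prod_{i=1}^3f_i(T^{h_ip}x)\,d\nu'=\E\prod_{i=1}^3\tilde f_i(\xi+h_id).
\end{equation}
Here $\xi$ is uniform in $G$, and $d$ is independent of $\xi$, with $\pi(d)$ uniform in $\Zh^\times$ and $d$ uniform on each fibre. This is a combination of two known results. By Frantzikinakis, Host and Kra \cite{FHK} (see also \cite[\S4]{FH}), the average over primes is the limit of the averages over all integers coprime to $W$, as $W$ runs through the primorials. By Furstenberg and Weiss \cite{FW}, in three-term averages along a progression each $f_i$ may be replaced by $\tilde f_i$. Since $(Wn+b)\alpha$ is equidistributed in $\pi^{-1}(b+W\Zh)$, we get \eqref{eq:Limit}.

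Put $y_i=\pi(\xi+h_id)$, and condition on all three $y_i$ being good. We claim that the $y_i$ then have the same law. Indeed $y_i=u(t+h_i)$, with $u\in\Zh^\times$ and $t\in\Zh$ uniform and independent. The conditioning involves only $t$, acts separately at each prime, and has positive probability by admissibility. Because of the factor $u$, the law of $y_i$ is determined by that of the valuations of $t+h_i$. These are independent. At $q\mid\Delta$ the valuation is $0$. At $q\nmid\Delta$ it is $1$ with probability $(q-1)/(q^2-3)$, and $0$ otherwise. None of this depends on $i$, which proves the claim. Let $\kappa$ be the density of the common law; it does not depend on $\nu'$.

For each colour $a$, let $A^a\subseteq G$ be the set where the conditional expectation of $1_{c=a}$ is positive. We may assume that these three sets are Borel and cover $G$. Let $\lambda_y(a)$ be the measure of $A^a$ in the fibre $\pi^{-1}(y)$, and let $S_y=\{a:\lambda_y(a)>0\}$. Then
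\begin{equation}\label{eq:Cover}
\sum_{a\in S_y}\lambda_y(a)\ge1.
\end{equation}

By \eqref{eq:Entropy}, the average of $\int\Phi_p\,d\nu'$ over primes is zero. We apply \eqref{eq:Limit}, and note that the law of $(\xi,d)$ is invariant under $G_0\times G_0$. It follows that almost surely \eqref{eq:Vanish} holds for the sets $A_i=G_0\cap(A^{e_i}-\xi-h_id)$, whenever $e_1+e_2+e_3=\rho$. Let $\mathcal T$ be the set of $(e_1,e_2,e_3)\in S_{y_1}\times S_{y_2}\times S_{y_3}$ with sum $\rho$. Lemma \ref{lmm:Kneser} shows that almost surely
\begin{equation}\label{eq:Triples}
\lambda_{y_1}(e_1)+\lambda_{y_2}(e_2)+\lambda_{y_3}(e_3)\le1\qquad\text{for all }(e_1,e_2,e_3)\in\mathcal T.
\end{equation}

\emph{Step 4: most fibres have one colour.} We consider the possible sizes of the three sets $S_{y_i}$, in any order.

If one size is $1$, the corresponding fibre measure is $1$, so $\mathcal T$ is empty. Two subsets of $\Z/3\Z$ whose sizes total at least $4$ have sumset $\Z/3\Z$. Hence the sizes are $(1,1,1)$ or $(1,1,2)$.

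If the sizes are $(2,2,2)$, write $S_{y_i}=\{b_i',b_i'+1\}$. After subtracting the $b_i'$, the set $\mathcal T$ is $\{000,111\}$, $\{100,010,001\}$ or $\{011,101,110\}$. We sum the left side of \eqref{eq:Triples} over $\mathcal T$. By \eqref{eq:Cover} the total is at least $3$ in the first case, and more than $3$ in the others. It exceeds $\#\mathcal T$, which is impossible.

If the sizes are $(2,2,3)$, the average of the left side of \eqref{eq:Triples} over $\mathcal T$ is more than $\frac12+\frac12$. If they are $(2,3,3)$, it is at least $\frac12+\frac13+\frac13$. Both are impossible.

If the sizes are $(3,3,3)$, the average is at least $1$, so equality holds throughout \eqref{eq:Triples}. To exclude this case, fix a norm on the real vector space $\widehat{G_0}\otimes\mathbb R$, which contains $\widehat{G_0}$. If $\#S_y=3$, let $\psi(y)$ be the infimum of $\|\chi\|$ over those $\chi\ne0$ at which the restriction of $1_{A^0}$ to $\pi^{-1}(y)$ has a non-zero Fourier coefficient. Otherwise let $\psi(y)=0$. The function $\psi$ is measurable, as $\widehat{G_0}$ is countable. In the case $(3,3,3)$, Lemma \ref{lmm:Kneser} gives
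\[\psi(y_2)=|\gamma_2|\,\|\chi\|>|\gamma_1|\,\|\chi\|=\psi(y_1).\]
In the cases $(1,1,1)$ and $(1,1,2)$ we have $\psi(y_2)=\psi(y_1)=0$. Thus $\psi(y_2)\ge\psi(y_1)$ almost surely. The two sides have the same law, so they are almost surely equal, and the case $(3,3,3)$ has probability zero.

Almost surely, then, at least two of the $y_i$ lie in the set $\mathcal Y=\{y:\#S_y=1\}$. Since the $y_i$ have the same law,
\[\int_{\mathcal Y}\kappa\ge\frac23.\]
On the event $\pi(x)\in\mathcal Y$, the colour $c(x)$ is $\nu'$-almost surely a function of $\pi(x)$. Now $j!\to0$ in $\Zh$, and translation is continuous on $L^1(\Zh)$. Therefore
\[\liminf_{j\to\infty}\int_{\mathcal M_{j!}}\kappa(\pi(x))\,d\nu'\ge\frac23.\]
By Fatou's lemma the same bound holds for $\nu$. This contradicts \eqref{eq:Spread}, and completes the proof of Proposition \ref{prpstn:Colour} and of Theorem \ref{thrm:Three}.

\end{document}
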